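\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,stmaryrd,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\bd}{\mathbf d}
\newcommand{\bk}{\mathbf k}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\bN}{\mathbf N}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[A short proof of Marshall's bound]{A Short Proof of Marshall's Bound for Cohomological Automorphic Forms on $GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
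Marshall obtained a power saving, in the weight aspect, for the number of cohomological cusp forms on $GL_2$ over a number field with a complex place. We give a short proof of his theorem, with Fu's exponent $\delta = 1$ and with any proper subset of the weights held fixed. The main estimate comes from Taylor's formula, the $p$-adic Stone--Weierstrass theorem and a count of monomials in the Weyl algebra. We use no completed cohomology, microlocalisation, trace formula or $\ell^2$-Betti numbers.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $F$ of degree $n = r_1 + 2r_2$, and number its infinite places so that the $r_1$ real ones come first. Write $\A$ and $\A_f$ for its adeles and finite adeles, $F_\infty$ for $F \otimes_\Q \R$, and $Z_\infty$ for the centre of $GL_2(F_\infty)$. A level is a compact open subgroup $K_f \subset GL_2(\A_f)$, and a weight is a tuple $\bd = (d_1, \ldots, d_{r_1+r_2})$ of positive even integers. We study the space $S_\bd(K_f)$ of cohomological cusp forms of weight $\bd$ on $X = GL_2(F) \backslash GL_2(\A) / K_f Z_\infty$. At fixed level, the trivial bound for its dimension is $O(\Delta(\bd))$, where
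\[
\Delta(\bd) = \prod_{i \le r_1} d_i \prod_{i > r_1} d_i^2 .
\]
For totally real $F$ this is the true order of growth, by work of Shimizu \cite{Sh}.

For all other fields Marshall \cite{M1} saved a power, even when only some of the weights grow. Given a proper subset $I$ of $\{1, \ldots, r_1+r_2\}$ and positive even integers $\bn = (n_i)_{i \in I}$, let $\mathcal D(\bn)$ consist of the weights with $d_i = n_i$ for every $i \in I$. The main theorem of \cite{M1} is the following statement with an exponent $-\delta$, for some $\delta = \delta(F) > 0$, in place of $-1$.

\begin{theorem}
\label{main}
Suppose that $r_2 \ge 1$, and fix $K_f$, $I$ and $\bn$. Then
\[
\dim S_\bd(K_f) \ll \big( \min_{i \notin I} d_i \big)^{-1} \Delta(\bd) \qquad \text{for } \bd \in \mathcal D(\bn).
\]
\end{theorem}

{\bf Remark}: The exponent is sharp for imaginary quadratic fields, where Finis, Grunewald and Tirao \cite{FGT} obtain $\gg d$ forms of weight $d$ by base change.

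\medskip

Marshall's proof uses the completed homology of Calegari and Emerton \cite{CE} together with a study of coinvariants of Iwasawa modules modulo $p$. In parallel weight, the published version \cite{M2} gives any $\delta < 1/3$. Hu \cite{Hu} reached any $\delta < 1/2$ using the mod $p$ representation theory of $GL_2(\Q_p)$. Fu \cite{Fu} then proved theorem \ref{main} for $I = \emptyset$, by microlocalising completed homology to a completed enveloping algebra in the sense of Ardakov and Wadsley \cite{AW1}. A central step there is that the Iwasawa algebra embeds in each specialisation of the completed enveloping algebra at a $\Z_p$-valued infinitesimal character. This occupies \cite[\S 5]{Fu}, and can also be deduced from the main results of \cite{AW2}. Guerrero S\'anchez and Souza \cite{GS} removed completed homology from Fu's proof. They quote his local estimate, and conclude by the vanishing of $\ell^2$-Betti numbers.

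Our argument is closest to those of \cite{Fu} and \cite{GS}, and simplifies them in two places. The first is the local estimate, which we prove from scratch by writing the action of a measure on polynomials as a differential operator. The embedding theorem is then replaced by lemma \ref{nonzero}, which holds because a nontrivial M\"obius transformation cannot fix a cubic irrational. The second is the global input. We need no limit multiplicity theorem, since the main term of our asymptotic formula can be evaluated at weights which carry no cusp forms. When the weight is fixed at every complex place, a suitable choice of $p$ makes such weights accessible.

Several ideas are borrowed. Counting in the endomorphism ring of the representation, reducing modulo $p$ to a domain, and using compactness of the space of $p$-adic weights all come from \cite[\S 3]{Fu}. Completed Weyl algebras are used in \cite{AW1}. The passage from single elements of the Iwasawa algebra to matrices, and then to a finite cochain complex, follows \cite{FL, GS}. The paper \cite{GS} also evaluates a main term at special weights, in order to compute the $\ell^2$-Betti numbers of hyperbolic $3$-manifolds. As far as we know, the proof of lemma \ref{nonzero}, the Weyl algebra form of the count, and the treatment of fixed complex weights are new.

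\section{Notation and outline of proof}

We first restate theorem \ref{main} as a bound for the cohomology of a congruence subgroup $\Gamma$ with coefficients in a tensor product $W_\bfm$ of symmetric powers. The coboundary maps which compute this cohomology are fixed matrices over an Iwasawa algebra $\Lambda$. Proposition \ref{kernel} says that each nonzero element of $\Lambda$ acts almost invertibly in large weight. By Gaussian elimination, $\dim H^q(\Gamma, W_\bfm) / \dim W_\bfm$ is therefore equal to a constant up to an acceptable error, and we finish by showing that the constant is zero.

\subsection{From cusp forms to cohomology}

Let $\Sigma$ be the set of embeddings $F \to \C$. For $\bfm \in \Z_{\ge 0}^\Sigma$, put
\[
W_\bfm = \bigotimes_{\sigma \in \Sigma} \Sym^{m_\sigma} \circ \, \sigma ,
\]
a complex representation of $SL_2(F_\infty)$. It is important that we allow $m_\sigma \ne m_{\bar\sigma}$.

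\begin{prop}
\label{cohom}
Suppose that $r_2 \ge 1$. Fix a congruence subgroup $\Gamma \subset SL_2(\OO_F)$, a nonempty set $J \subset \Sigma$, and the entries $m_\sigma$ for $\sigma \notin J$. Then for every $q$,
\[
\dim H^q(\Gamma, W_\bfm) \ll \frac{\dim W_\bfm}{\min_{\sigma \in J} (m_\sigma + 1)} .
\]
\end{prop}

To deduce theorem \ref{main}, recall that the coefficient system of weight $\bd$ is $W_\bfm$, where $m_\sigma = d_i - 2$ if $\sigma$ induces the real place $i$, and $m_\sigma = d_i/2 - 1$ if $\sigma$ induces the complex place $i$. The finitely many components of $X$ are quotients of the identity component of $PGL_2(F_\infty)$ by arithmetic groups $\Gamma_1, \ldots, \Gamma_h$. There is one congruence subgroup $\Gamma \subset SL_2(\OO_F)$ whose image has finite index in all of them. The Eichler--Shimura map embeds $S_\bd(K_f)$ in $\bigoplus_l H^{r_1+r_2}(\Gamma_l, W_\bfm)$; see \cite[\S 3]{Ha} and \cite[corollary 5.5]{Bo}. Pulling back to $\Gamma$ is injective in characteristic zero, so
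\[
\dim S_\bd(K_f) \le h \dim H^{r_1+r_2}(\Gamma, W_\bfm).
\]
Now let $J$ be the set of embeddings which induce a place outside $I$. Since $d_i/2 \le m_\sigma + 1 \le d_i$, proposition \ref{cohom} gives the theorem.

\subsection{The Iwasawa algebra}
\label{iwasawa}

Let $p$ be an odd prime, $E$ a finite unramified extension of $\Q_p$, and $\OO$ its ring of integers. For $t \ge 1$, set
\[
G = \ker \big( SL_2(\OO) \to SL_2(\OO/p) \big), \qquad \GG = G^t, \qquad \Lambda = \OO \llbracket \GG \rrbracket .
\]
We view $\Lambda$ as the algebra of $\OO$-valued measures on $\GG$. A representation of $\GG$ will mean a continuous one on a finite dimensional $E$-vector space, and $\mu \in \Lambda$ acts on it by $\int g \, d\mu(g)$. We quote two classical facts.

\begin{enumerate}
\item[(a)] (Lazard.) The rings $\Lambda$ and $\Lambda / p$ are left and right Noetherian domains. Indeed $\GG$ is a uniform pro-$p$ group, so the graded ring of $\F_p \llbracket \GG \rrbracket$, and hence that of $\Lambda/p$, is a polynomial ring \cite[theorem 7.24]{DSMS}.

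\item[(b)] (Stone--Weierstrass, \cite{Ka}.) Let $E'$ be a finite extension of $\Q_p$. An $E'$-algebra of continuous functions from a profinite set to $E'$ which contains the constants and separates points is uniformly dense in the algebra of all such functions.
\end{enumerate}

For $\bfm \in \Z_{\ge 0}^t$, let $V_\bfm$ be the representation $\Sym^{m_1} \boxtimes \cdots \boxtimes \Sym^{m_t}$ of $\GG$, and put $\epsilon(\bfm) = 1 / \min_i (m_i + 1)$. The saving in theorem \ref{main} comes from the following estimate, which for $E = \Q_p$ is a form of Fu's local theorem.

\begin{prop}
\label{kernel}
If $\mu \in \Lambda$ is nonzero, then $\dim \ker (\mu | V_\bfm) \ll_\mu \epsilon(\bfm) \dim V_\bfm$.
\end{prop}

{\bf Structure of the paper}: Section \ref{weyl} proves proposition \ref{kernel}. Section \ref{matrices} turns it into an asymptotic formula for cohomology, and section \ref{vanishing} shows that the main term of this formula vanishes.

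\section{Kernels of elements of $\Lambda$}
\label{weyl}

Throughout this section $\mu \in \Lambda$ is fixed and nonzero. We use multi-index notation in the variables $z = (z_1, \ldots, z_t)$, and compare multi-indices entry by entry.

\subsection{Measures as differential operators}

Let $A$ be the Weyl algebra over $\OO$ on $z_1, \ldots, z_t$ and $\partial_1, \ldots, \partial_t$. It is free over $\OO$ on the monomials $z^\alpha \partial^\beta$. Let $A(\bk)$ be the span of those with $\alpha, \beta \le \bk$. The relations $\partial_i z_i = z_i \partial_i + 1$ give
\begin{equation}
\label{product}
A(\bk) A(\bk') \subset A(\bk + \bk').
\end{equation}
The $p$-adic completion $\widehat A$ consists of the series $\sum c_{\alpha\beta} z^\alpha \partial^\beta$ with $c_{\alpha\beta} \to 0$ in $\OO$. It acts on the $p$-adic completion $\OO\langle z \rangle$ of $\OO[z]$, and so on $\OO\langle z \rangle[1/p]$. The ring $\widehat A / p = A / p$ is a domain, because its graded ring for the total degree is a polynomial ring. (We never let $A/p$ act on polynomials modulo $p$, where it would not act faithfully.)

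For $g \in \GG$ with components $\left( \begin{smallmatrix} a_i & b_i \\ c_i & d_i \end{smallmatrix} \right)$ and $\lambda \in \Z_p^t$, define
\[
zg = \left( \frac{a_i z_i + c_i}{b_i z_i + d_i} \right)_{1 \le i \le t}, \qquad j_\lambda(g,z) = \prod_{i=1}^t (b_i z_i + d_i)^{\lambda_i},
\]
the powers being given by the binomial series. As $g \equiv 1 \pmod p$, both $j_\lambda(g,z) - 1$ and the entries of $zg - z$ lie in $p \OO\langle z \rangle$. We realise $V_\bfm$ as the $E$-span of the $z^\alpha$ with $\alpha \le \bfm$, with the usual action $(gf)(z) = j_\bfm(g,z) f(zg)$. Put
\[
P_\lambda(g) = \sum_\beta j_\lambda(g,z) \frac{(zg - z)^\beta}{\beta!} \, \partial^\beta, \qquad P_\lambda = \int_\GG P_\lambda(g) \, d\mu(g).
\]
Since $p$ is odd, $p^{|\beta|} / \beta!$ has valuation at least $|\beta|/2$. The series therefore converges uniformly to a continuous function $\GG \times \Z_p^t \to \widehat A$, and so $\lambda \mapsto P_\lambda$ is a continuous map $\Z_p^t \to \widehat A$. Taylor's formula says that $P_\bfm(g) f = gf$ for $f \in V_\bfm$. Hence
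\begin{equation}
\label{taylor}
P_\bfm f = \mu f \qquad \text{for } f \in V_\bfm .
\end{equation}

\begin{lemma}
\label{nonzero}
$P_\lambda \ne 0$ for every $\lambda \in \Z_p^t$.
\end{lemma}

\begin{proof}
Choose $\theta$ integral over $\OO$ such that $E' = E(\theta)$ has degree $3$ over $E$, and let $w = (\theta, \ldots, \theta)$. If $\left( \begin{smallmatrix} a & b \\ c & d \end{smallmatrix} \right) \in G$ fixes $\theta$, then $b\theta^2 + (d-a)\theta - c = 0$. The matrix is then scalar, and it is the identity because $-1 \notin G$. Thus $g \mapsto wg$ is injective on $\GG$. By (b), the functions $g \mapsto \varphi(wg)$, with $\varphi$ a polynomial over $E'$, are dense in $C(\GG, E')$.

Suppose that $P_\lambda = 0$. Evaluating the coefficient of $\partial^\beta$ at $z = w$ gives
\[
\int_\GG j_\lambda(g,w) (wg - w)^\beta \, d\mu(g) = 0 \qquad \text{for all } \beta.
\]
So $\mu$ annihilates $j_\lambda(g,w) \varphi(wg)$ for every polynomial $\varphi$. These functions are also dense, as $j_\lambda(g,w)$ is continuous and takes unit values. Hence $\mu = 0$, a contradiction.
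\end{proof}

\subsection{Proof of proposition \ref{kernel}}

By lemma \ref{nonzero} we may write $P_\lambda = p^{v(\lambda)} Q_\lambda$ with $Q_\lambda \in \widehat A \setminus p \widehat A$. For $\lambda'$ near $\lambda$ we have $P_{\lambda'} \equiv P_\lambda$ modulo $p^{v(\lambda)+1}$, so the class of $Q_\lambda$ in $A/p$ is locally constant in $\lambda$. As $\Z_p^t$ is compact, this class takes finitely many values. There is therefore a tuple $\bN = (N, \ldots, N)$ such that
\begin{equation}
\label{degree}
Q_\lambda \in A(\bN) + p \widehat A \qquad \text{for all } \lambda \in \Z_p^t .
\end{equation}
We may assume that $\bfm \ge \bN$, since otherwise $\epsilon(\bfm) \ge 1/N$ and the bound is trivial.

For $R = \sum c_{\alpha\beta} z^\alpha \partial^\beta \in \widehat A$, define $[R] \in \End(V_\bfm)$ by applying $R$ and then discarding the monomials $z^\alpha$ with $\alpha \not\le \bfm$. We claim that $[R] \ne 0$ whenever $c_{\alpha\beta} \ne 0$ for some $\alpha, \beta \le \bfm$. Indeed, if $\beta$ is minimal among such pairs, then
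\[
[R] z^\beta = \beta! \sum_{\alpha \le \bfm} c_{\alpha\beta} z^\alpha \ne 0 .
\]

Let $B \in A(\bfm - \bN)$ be nonzero modulo $p$. Then $B Q_\bfm$ is nonzero modulo $p$, because $A/p$ is a domain. It lies in $A(\bfm) + p \widehat A$ by (\ref{product}) and (\ref{degree}), so the claim gives $[B Q_\bfm] \ne 0$. It follows that $B \mapsto [B Q_\bfm]$ extends to an injective linear map
\[
A(\bfm - \bN) \otimes_\OO E \longrightarrow \End(V_\bfm).
\]
By (\ref{taylor}), everything in its image vanishes on $\ker(\mu | V_\bfm)$. Writing $\kappa$ for the dimension of this kernel and $D = \prod (m_i + 1)$ for that of $V_\bfm$, we obtain
\[
\prod_{i=1}^t (m_i + 1 - N)^2 \le D (D - \kappa).
\]
Dividing by $D^2$ gives
\[
1 - \kappa / D \ge \big( 1 - N \epsilon(\bfm) \big)^{2t} \ge 1 - 2tN \epsilon(\bfm),
\]
and so $\kappa \le 2tN \epsilon(\bfm) D$. \qed

\section{Extension to cohomology}
\label{matrices}

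An $a \times b$ matrix $M$ over $\Lambda$ defines a map $V^b \to V^a$ for each representation $V$ of $\GG$. We denote the rank of this map by $\rank(M|V)$.

\begin{lemma}
\label{gauss}
Given $M$, there are an integer $r(M)$ and nonzero $\mu_1, \ldots, \mu_l \in \Lambda$ such that
\[
\big| \rank(M|V) - r(M) \dim V \big| \le \sum_{k=1}^l \dim \ker (\mu_k | V)
\]
for every representation $V$. If $M : \Lambda^b \to \Lambda^a$ is injective, we may take $r(M) = b$.
\end{lemma}

\begin{proof}
In a Noetherian domain, any two nonzero elements have a nonzero common left multiple and a nonzero common right multiple. We can therefore make $M$ diagonal by a finite sequence of operations of two kinds:
\begin{itemize}
\item invertible elementary row and column operations;
\item multiplication of a row on the left, or a column on the right, by a nonzero $\nu \in \Lambda$.
\end{itemize}
The first kind preserves $\rank(M|V)$, and the second changes it by at most $\dim \ker(\nu | V)$. Let $r(M)$ be the number of nonzero entries of the diagonal matrix, and let the $\mu_k$ be these entries together with the multipliers $\nu$. This gives the inequality. Each operation composes $M$ with an injective endomorphism of $\Lambda^a$ or $\Lambda^b$. So if $M$ is injective, the diagonal matrix has no zero column.
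\end{proof}

In the next statement $U$ will account for the fixed weights. The twist $T$ is needed only when the weight is fixed at every complex place.

\begin{prop}
\label{asymp}
Let $\Gamma$ be a group with a finite classifying space, $\Gamma \to \GG$ a homomorphism, and $U$ a finite dimensional representation of $\Gamma$ over $E$. There are integers $b_q$ such that, for every continuous homomorphism $T : \GG \to GL_s(\OO)$ which is trivial modulo $p$,
\[
\dim H^q(\Gamma, U \otimes T \otimes V_\bfm) = \big( s \, b_q + O(\epsilon(\bfm)) \big) \dim V_\bfm .
\]
The implied constant may depend on $T$, but $b_q$ does not.
\end{prop}

\begin{proof}
We first show that every nonzero $\mu \in \Lambda$ satisfies
\begin{equation}
\label{twist}
\dim \ker (\mu | T \otimes V_\bfm) \ll_{\mu, T} \epsilon(\bfm) \dim V_\bfm .
\end{equation}
We may assume that $\mu \notin p\Lambda$. The action of $\mu$ on $T \otimes V_\bfm = V_\bfm^s$ is given by the matrix $M$ over $\Lambda$ whose entries are the measures $T_{kl}(g) \, d\mu(g)$. Modulo $p$, this matrix is $\mu$ times the identity. Since $\Lambda/p$ is a domain, $M$ is injective on $(\Lambda/p)^s$, and hence on $\Lambda^s$. So $r(M) = s$, and (\ref{twist}) follows from lemma \ref{gauss} and proposition \ref{kernel}.

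Let $c_q$ be the number of $q$-cells in the classifying space. For any representation $V$ of $\GG$, the cellular $q$-cochains with coefficients in $U \otimes V$ form the space $V^{c_q \dim U}$. The coboundary on this space is given by a matrix over $E[\Gamma]$ which does not depend on $V$. After multiplication by a power of $p$, it maps to a matrix $M_q$ over $\Lambda$. Thus
\[
\dim H^q(\Gamma, U \otimes V) = c_q \dim U \dim V - \rank(M_q | V) - \rank(M_{q-1} | V).
\]
Take $V = T \otimes V_\bfm$, and apply lemma \ref{gauss} and (\ref{twist}). This proves the proposition with $b_q = c_q \dim U - r(M_q) - r(M_{q-1})$.
\end{proof}

\section{Vanishing of the main term}
\label{vanishing}

We return to a congruence subgroup $\Gamma \subset SL_2(\OO_F)$. If $\Gamma$ is torsion free, the Borel--Serre compactification $\overline Y$ of its locally symmetric space is a finite classifying space for it. The components of $\partial \overline Y$ are classifying spaces for the stabilisers of the finitely many cusps \cite{BS}. The following lemma is standard.

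\begin{lemma}
\label{unbalanced}
Let $\Gamma$ be torsion free. Then $\dim H^q(\Gamma, W_\bfm) \ll_\Gamma 1$, uniformly over all $\bfm \in \Z_{\ge 0}^\Sigma$ such that $m_\rho \ne m_{\bar\rho}$ for some $\rho \in \Sigma$.
\end{lemma}

\begin{proof}
A class which restricts to zero on $\partial \overline Y$ is represented by a square integrable harmonic form. It therefore comes from the groups $H^q(\mathfrak g, K; \pi \otimes W_\bfm)$, with $\pi$ in the discrete spectrum of $L^2(\Gamma \backslash SL_2(F_\infty))$; see \cite{BG} and \cite[\S 3]{Ha}. For unitary $\pi$ these groups vanish unless $W_\bfm$ is isomorphic to its conjugate dual \cite[II.6.12]{BW}, that is, unless $m_\sigma = m_{\bar\sigma}$ for all $\sigma$. Hence $H^q(\Gamma, W_\bfm)$ injects into $H^q(\partial \overline Y, W_\bfm)$.

The stabiliser of a cusp is an extension of a group of units, of rank less than $n$, by a unipotent lattice $\Gamma_u \simeq \Z^n$. The cohomology of $\Gamma_u$ is computed by the Koszul complex of the operators $u_k - 1$, where $u_1, \ldots, u_n$ is a basis. These differ from the operators $\log u_k$ by commuting invertible factors. The $\log u_k$ span the same space as the raising operators of the $n$ factors $\Sym^{m_\sigma}$, each of which is a single Jordan block on its factor. So $H^*(\Gamma_u, W_\bfm)$ has dimension $2^n$ by the K\"unneth formula. By the Hochschild--Serre spectral sequence, each cusp contributes at most $4^n$ to $\dim H^*(\partial \overline Y, W_\bfm)$.
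\end{proof}

\begin{proof}[Proof of proposition \ref{cohom}]
Let $L \subset \C$ be the Galois closure of $F$. Let $E$ be the completion of $L$ at a prime above an odd prime $p$ which is unramified in $L$; we shall make a more specific choice in case 2 below. Shrinking $\Gamma$ can only increase the dimension of its cohomology, so we may assume that $\Gamma$ is torsion free and trivial modulo $p$. Then $\gamma \mapsto (\sigma(\gamma))_{\sigma \in J}$ maps $\Gamma$ to the group $\GG = G^J$ of section \ref{iwasawa}.

As a representation of $\Gamma$, $W_\bfm$ is defined over $L$. We may therefore compute the dimension of its cohomology over $E$ instead of $\C$. The factors of $W_\bfm$ indexed by $J$ then form the representation $V_{\bfm_J}$, where $\bfm_J = (m_\sigma)_{\sigma \in J}$.

\medskip

{\bf Case 1}: {\it $J$ contains a non-real embedding $\rho$.} Apply proposition \ref{asymp} with $T$ trivial and $U = \bigotimes_{\sigma \notin J} \Sym^{m_\sigma} \circ \, \sigma$. This gives
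\[
\dim H^q(\Gamma, W_\bfm) = \big( b_q + O(\epsilon(\bfm_J)) \big) \dim V_{\bfm_J}.
\]
Let all entries of $\bfm_J$ tend to infinity subject to $m_\rho \ne m_{\bar\rho}$. The left hand side stays bounded by lemma \ref{unbalanced}, so $b_q = 0$. The formula is now the required bound, for all $\bfm_J$.

\medskip

{\bf Case 2}: {\it Every embedding in $J$ is real.} Choose $\sigma_0 \in J$, a non-real $\rho \in \Sigma$, and $\tau \in \Gal(L/\Q)$ with $\tau \sigma_0 = \rho$. By the Chebotarev density theorem, we may take the prime defining $E$ to have Frobenius element $\tau$. Then $\tau$ extends to a continuous automorphism of $E$. For each $k \ge 0$,
\[
T_k(g) = \Sym^k \big( \tau(g_{\sigma_0}) \big)
\]
is therefore a continuous homomorphism $\GG \to GL_{k+1}(\OO)$. It is trivial modulo $p$, and it restricts to $\Sym^k \circ \, \rho$ on $\Gamma$. Proposition \ref{asymp}, applied with $U = \bigotimes_{\sigma \notin J \cup \{\rho\}} \Sym^{m_\sigma} \circ \, \sigma$, gives
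\[
\dim H^q(\Gamma, U \otimes T_k \otimes V_{\bfm_J}) = \big( (k+1) b_q + O_k(\epsilon(\bfm_J)) \big) \dim V_{\bfm_J}
\]
with $b_q$ independent of $k$. The coefficient system here is $W_\bfm$ with $m_\rho$ replaced by $k$.

Since $\bar\rho \notin J$, the entry $m_{\bar\rho}$ is fixed, and we may take $k = m_{\bar\rho} + 1$. By lemma \ref{unbalanced} the left hand side is then bounded as all entries of $\bfm_J$ tend to infinity, so $b_q = 0$. Taking $k = m_\rho$ now gives the required bound. This completes the proof of proposition \ref{cohom}, and with it that of theorem \ref{main}.
\end{proof}

\end{document}
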